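# Dynamics and Lieb-Robinson estimates for crystals with polynomial interactions: the critical dimension.

Claude

*Autonomous unpublished manuscript*

**Abstract.** For infinite quantum lattices of oscillators with polynomial interactions of degree $s$, we construct the dynamics at positive energy density, with Lieb-Robinson bounds, in dimension $d\le 2s/(s-2)$. For quartic interactions this means $d\le4$. In every dimension $d\ge5$ we give a stable, translation invariant quartic crystal whose classical motion, started from bounded data, blows up in finite time.

## 1. Introduction. Statement of results.

A crystal is modelled by infinitely many coupled oscillators, and the first question about such a system is whether it has a time evolution. For bounded interactions the answer follows from the estimate of Lieb and Robinson [L-R]. For quantum oscillators, propagation estimates and the infinite volume dynamics were obtained in [N-R-S-S], [N-S-S-S-Z], and by Amour, Lévy-Bruhl and Nourrigat [A-L-N], for potentials with bounded second derivatives.

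Very recently, Lemm and Siebert [L-S] and Shang, Kim and Kuwahara [S-K-K] have treated polynomial one-site potentials. Their coupling between sites is bilinear, so that the energy current is of lower order than the energy. This fails when the coupling itself is anharmonic, as in the Fermi-Pasta-Ulam crystal.

The difficulty is already present in classical mechanics. Lanford, Lebowitz and Lieb [L-L-L] need either dominant one-site forces or data typical of a Gibbs measure. Buttà and Marchioro [B-M] treat polynomial couplings out of equilibrium under a restriction on the dimension, namely $d\le3$ in the quartic case. To our knowledge, it was not known whether any such restriction is necessary.

We have two purposes. The first is to construct the quantum dynamics for polynomial couplings, up to and including a critical dimension. The second is to show that, for quartic crystals, the classical dynamics does break down above this dimension.

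*Hypotheses on the potential.* Each site $x\in\mathbb Z^d$ carries a position $q_x$ and a momentum $p_x$ in $\mathbb R^\nu$. Set $\Lambda_R=\{-R,\dots,R\}^d$. We fix a range $L$ and an even integer $s\ge4$.

(H) The potential $V$ is a finite sum of terms $W(\xi)$. Here $\xi$ is a vector valued linear function of $(q_y)_{y\in\Lambda_L}$, and $W\ge1$ is a polynomial of degree at most $s$ whose homogeneous part of top degree is positive for $\xi\ne0$.

One may take $\xi=q_0$ or $\xi=q_y-q_0$, so pinned and unpinned crystals are both allowed. With $V_x$ the translate of $V$ by $x$, we set, for finite $\Lambda$,
$$H_\Lambda=\frac12\sum_{x\in\Lambda}|p_x|^2+\sum_{x+\Lambda_L\subset\Lambda}V_x,\qquad e_x=\frac12|p_x|^2+V_x,\qquad \theta=\frac12-\frac1s .$$
An excitation of energy $E$ can travel at a speed of order $E^\theta$, and a ball of radius $R$ contains an energy of order $R^d$. The relevant parameter is therefore $d\theta$.

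*The quantum dynamics.* Let $\mathcal A$ be the norm closure of the union of the algebras $\mathcal L(L^2(\mathbb R^{\nu\Lambda}))$, and set $\alpha^{(t)}_\Lambda(A)=e^{itH_\Lambda}Ae^{-itH_\Lambda}$. A Weyl operator is an operator $\exp i\sum(u_x\cdot q_x+v_x\cdot p_x)$ with finite support. All states $\omega$ are supposed locally normal, and $(\pi,\Omega)$ denotes their GNS representation. Set
$$N_\omega(\Lambda,E)=\omega\big(H_\Lambda(H_\Lambda+E)^{-1}\big).$$
Let $\mathcal S$ be the set of states such that, for some $\eta>0$,
$$N_\omega(\Lambda_R,R^{1/\theta-\eta})=O(R^{-\eta}).\tag{1.1}$$
If $d\theta<1$, then $\mathcal S$ contains every state with $\sup_x\omega(e_x)<\infty$. No higher moment, clustering or invariance is required.

**Theorem 1.1.** *Assume $d\theta<1$ and $\omega\in\mathcal S$. For all $A\in\mathcal A$ and $t\in\mathbb R$, the operators $\pi(\alpha^{(t)}_\Lambda(A))$ converge strongly as $\Lambda$ increases to $\mathbb Z^d$. The limit $\pi_t(A)$ is strongly continuous in $t$. The states $\omega_t=\langle\Omega,\pi_t(\cdot)\Omega\rangle$ belong to $\mathcal S$, and $(\omega_t)_{t'}=\omega_{t+t'}$.*

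**Theorem 1.2.** *Assume $d\theta<1$ and $\sup_x\omega(e_x)\le K$. If $A$ and $B$ are Weyl operators whose supports are at distance $R\ge 1$, then*
$$\big\|[\pi_t(A),\pi(B)]\Omega\big\|^2\le C\,K\,(1+|t|)^{1/\theta}R^{\,d-1/\theta}.$$
*The constant depends only on the model and on $A$ and $B$ up to translations.*

The propagation is thus confined to $R\lesssim|t|^{1/(1-d\theta)}$.

In the critical case $d\theta=1$ we assume that, for some $K$ and all $n$,
$$\omega\big(\mathbf 1(H_Q>KR^d)\big)\le C_nR^{-n}\quad\text{for every cube $Q$ of side at most $R$.}\tag{1.2}$$
This holds for product states with uniformly bounded moments of every order, since the centered moment of order $2k$ of $H_Q$ is then $O(|Q|^k)$.

**Theorem 1.3.** *Assume $d\theta=1$ and (1.2). For all $t\in\mathbb R$ and $A\in\mathcal A$, the limit $\omega_t(A)=\lim_R\omega(\alpha^{(t)}_{\Lambda_R}(A))$ exists, and $\omega_t$ is a locally normal state. For a Weyl operator and fixed $t$, the error is $O(R^{-\infty})$.*

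*The classical dynamics.* We call a configuration bounded if $\sup_xe_x<\infty$. The equations for the $p_x$ and the translates of the $\xi$ are locally Lipschitz in $\ell^\infty$. Hence bounded data have a unique maximal solution which is bounded on compact time intervals.

**Theorem 1.4.** *If $d\theta\le1$, this solution is global. Moreover $\sup_xe_x(t)$ is at most $C(1+|t|)^{d/(1-d\theta)}$ if $d\theta<1$, and at most $Ce^{C|t|}$ if $d\theta=1$.*

**Theorem 1.5.** *For each $d\ge2$ there is a potential satisfying (H), with $V-1$ a homogeneous quartic polynomial, which has the following properties.*

*(i) If $d\ge5$, there is a solution with bounded data which stays bounded on compact subsets of an interval $[0,T[$, with $T<\infty$, and satisfies*
$$\limsup_{t\to T}\ \sup_xe_x(t)=+\infty .$$
*As $t\to T$ it converges, site by site, to a bounded configuration. One has $\sum_{x\in\Lambda_R}e_x(t)\le CR^d$ uniformly for $t\le T$ and $R\ge1$.*

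*(ii) If $d=2$ or $3$, there are data, bounded uniformly in $R$, for which $\sup_xe_x(t)\ge R^d$ at some time $t\le CR^{1-d/4}\log R$.*

So all quartic crystals satisfying (H) have a global bounded classical dynamics if and only if $d\le4$. By scaling, the data in (i) may be taken arbitrarily small. Reversing time from $T$ gives bounded data with two different solutions, both of bounded mean energy density. Point (ii) shows that the exponents of Theorem 1.4 are optimal for $s=4$ and $d=2,3$.

Theorem 1.5 is a classical statement. We do not prove a breakdown of the quantum dynamics for $d\ge5$, nor the group law in Theorem 1.3.

The commutator estimate of section 2 is that of [A-L-N, Proposition 5.1]. We rely on its scaling, noted there: the speed is the square root of the size of the Hessian. Truncation of the interaction is also the strategy of [L-S] and [S-K-K]. Theorem 1.4 follows the energy method of Fritz and Dobrushin [F-D], and is essentially in [B-M] when $d\theta<1$. The idea that a hierarchy of collisions might defeat this method also goes back to [F-D]. In Theorem 1.5, the use of synchronized generations and of a chain of periodic orbits is inspired by [C-K-S-T-T], and the gluing is a form of Lin's method [LI].

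Sections 2 and 3 concern finite systems. Theorems 1.1 to 1.4 are proved in section 4, and Theorem 1.5 in sections 5 and 6. Two results on ordinary differential equations are postponed to the appendices.

## 2. Truncated potentials and commutators.

We write the proofs for a single term $W$, of degree $s$. In general each term is truncated separately. Constants never depend on $\Lambda$, $E$ or $t$ unless this is indicated.

**Lemma 2.1.** *There are $C_1,C,c>0$ such that, if $x+\Lambda_L\subset\Lambda$, $E\ge1$ and $F\ge C_1E$,*
$$\|\mathbf 1(V_x\ge F)\,\mathbf 1(H_\Lambda\le E)\|\le Ce^{-c\sqrt F}.$$

*Proof.* Since $|\nabla V_x|\le CV_x$, the sets $\{V_x\ge F\}$ and $\{V_x\le F/2\}$ are at a distance bounded below, in the finitely many variables on which $V_x$ depends. A Brownian path goes from the first to the second within time $\tau$ with probability at most $Ce^{-c/\tau}$. All the potentials are nonnegative, so the Feynman-Kac formula and the Cauchy-Schwarz inequality give
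$$\|\mathbf 1(V_x\ge F)e^{-\tau H_\Lambda}\|^2\le e^{-\tau F}+Ce^{-c/\tau}.$$
Take $\tau=F^{-1/2}$ and use $\|e^{\tau H_\Lambda}\mathbf 1(H_\Lambda\le E)\|\le e^{\sqrt F/C_1}$, with $C_1$ large. $\square$

Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $]-\infty,C_1]$ and to $1$ on $[2C_1,\infty[$. For $E\ge1$ set
$$V_x^E=V_x\,\big(1-\chi(V_x/2E)\big).$$
Let $H_{\Lambda,E}$ and $\alpha^{(t)}_{\Lambda,E}$ be the corresponding Hamiltonian and evolution.

We have $V^E=E\,w_E(E^{-1/s}\xi)$, with $w_E$ in a bounded subset of $C_c^\infty$. For linear $l$ one has $\|[e^{il(q)},B]\|\le\|[l(q),B]\|$. Fourier inversion then gives
$$\|[V_x^E,B]\|\le CE^{1/2+\theta}\!\!\sum_{y\in x+\Lambda_L}\!\!\|[q_y,B]\|,\qquad\|[\nabla V_x^E,B]\|\le CE^{2\theta}\!\!\sum_{y\in x+\Lambda_L}\!\!\|[q_y,B]\|,\tag{2.1}$$
a sum over the $\nu$ components being understood. For a finite set $X$, put
$$\|B\|_1=\|B\|+\sum_y\big(\|[q_y,B]\|+\|[p_y,B]\|\big),$$
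$$|B|_{X,E}=\sum_ye^{\operatorname{dist}(y,X)}\big(E^\theta\|[q_y,B]\|+\|[p_y,B]\|\big).$$

**Proposition 2.2.** *There is $v\ge1$ such that, for local $B$,*
$$|\alpha^{(t)}_{\Lambda,E}(B)|_{X,E}\le e^{vE^\theta|t|}\,|B|_{X,E}.\tag{2.2}$$
*If $A$ is supported in $X\subset\Lambda'\subset\Lambda$ and $r=\operatorname{dist}(X,\Lambda\setminus\Lambda')$, then*
$$\|\alpha^{(t)}_{\Lambda,E}(A)-\alpha^{(t)}_{\Lambda',E}(A)\|\le CE\,\|A\|_1\,e^{vE^\theta|t|-r}.\tag{2.3}$$
*If $E$ is a monotone step function of time, (2.3) holds with $\max E$ in the prefactor and $v\int E^\theta dt$ in the exponent.*

*Proof.* The Dyson series around the free motion and (2.1) show that $B(t)=\alpha^{(t)}_{\Lambda,E}(B)$ has bounded commutators with the $q_y$ and $p_y$ if $B$ does. In the weak sense,
$$\frac d{dt}[q_y,B(t)]=i[H_{\Lambda,E},[q_y,B(t)]]-[p_y,B(t)],$$
$$\frac d{dt}[p_y,B(t)]=i[H_{\Lambda,E},[p_y,B(t)]]+\sum_x[\partial_{q_y}V_x^E,B(t)]$$
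for $y\in\Lambda$. The first terms on the right generate isometries. Duhamel's formula, (2.1) and Gronwall's lemma give (2.2).

The left side of (2.3) is at most the time integral of $\sum_x\|[V_x^E,\alpha^{(t')}_{\Lambda',E}(A)]\|$, where the sum is over the terms present in $\Lambda$ and not in $\Lambda'$. These are supported at distance at least $r-2L$ from $X$. Hence (2.1) and (2.2) give (2.3). For a step function one applies (2.2) on each step. The changes of norm cost at most $(\max E)^\theta$ in all. $\square$

## 3. Evolution for a finite number of sites.

We work in the GNS space of a state $\omega$ and omit $\pi$.

**Proposition 3.1.** *For every unit vector $\Phi$,*
$$\|(e^{-itH_\Lambda}-e^{-itH_{\Lambda,E}})\Phi\|\le2\,\|\mathbf 1(H_\Lambda>E)\Phi\|+C|t|e^{-c\sqrt E}.$$

*Proof.* Lemma 2.1, summed over dyadic $F$, gives $\|(V_x-V_x^E)\mathbf 1(H_\Lambda\le E)\|\le Ce^{-c\sqrt E}$. Since $V_x\ge1$, the projection $\mathbf 1(H_\Lambda\le E)$ vanishes unless $H_\Lambda$ has at most $E$ potential terms. Apply Duhamel's formula on its range, which is invariant under $e^{-itH_\Lambda}$. $\square$

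The function $h\mapsto h/(h+E)$ is operator monotone, so $N_\omega(\Lambda,E)$ increases with $\Lambda$. Moreover $\|\mathbf 1(H_\Lambda>E)\Omega\|^2\le2N_\omega(\Lambda,E)$. If $A$ is a Weyl operator and $\Lambda\supset\Lambda_L$, then $A^*H_\Lambda A\le C_AH_\Lambda$, and therefore
$$N_{\omega(A^*\,\cdot\,A)}(\Lambda,E)\le C_A\,N_\omega(\Lambda,E).\tag{3.1}$$

**Proposition 3.2.** *With the notations of (2.3), and $\Lambda'\supset\Lambda_L$, set*
$$\Delta=\|A\|\big(N_\omega(\Lambda,E)^{1/2}+|t|e^{-c\sqrt E}\big)+E\,\|A\|_1e^{vE^\theta|t|-r}.$$
*Then $|\omega(\alpha^{(t)}_\Lambda(A)-\alpha^{(t)}_{\Lambda'}(A))|\le C\Delta$. If $A$ is a Weyl operator, then also $\|(\alpha^{(t)}_\Lambda(A)-\alpha^{(t)}_{\Lambda'}(A))\Omega\|\le C_A\Delta$.*

*Proof.* Proposition 3.1 allows us to replace both evolutions by the truncated ones, which are compared by (2.3). For the second assertion, let $U$ and $U_E$ be the true and truncated propagators, and write
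$$U^*AU-U_E^*AU_E=(U^*-U_E^*)AU+U_E^*A(U-U_E).$$
Proposition 3.1 applies to $AU\Omega$, by conservation of energy and (3.1). $\square$

## 4. Existence of the dynamics and Lieb-Robinson inequalities.

*Proof of Theorem 1.1. First step.* Set $E_R=R^{1/\theta-\eta}$, with $\eta$ small, so that $E_R^\theta=o(R)$. Let $A$ be a Weyl operator and $\Lambda\supset\Lambda_R$. Apply Proposition 3.2 to the consecutive sets $\Lambda\cap\Lambda_{2^jR}$, with $E=E_{2^{j+1}R}$, and sum over $j$. This gives
$$\|(\alpha^{(t)}_\Lambda(A)-\alpha^{(t)}_{\Lambda_R}(A))\Omega\|\le CR^{-\eta/2},\tag{4.1}$$
locally uniformly in $t$ and in the parameters of $A$.

Fix a finite $X$ and a sequence $\Lambda^k$ increasing to $\mathbb Z^d$. Let $\rho_{k,t}$ be the density matrix of $\omega\circ\alpha^{(t)}_{\Lambda^k}$ on $X$. We use the quantum Lévy theorem [C-H]: density matrices whose characteristic functions converge pointwise to a continuous function converge in trace norm. By (4.1), the $\rho_{k,t}$ with $|t|\le T$ form a relatively compact set of trace class operators.

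Any $A$ supported in $X$ is the strong limit of a bounded sequence $(A_j)$ of combinations of Weyl operators. By compactness, $\operatorname{Tr}\rho_{k,t}|A-A_j|^2\to0$ uniformly in $k$ and $|t|\le T$. Hence $\alpha^{(t)}_{\Lambda^k}(A)\Omega$ converges locally uniformly in $t$, and $\omega_t$ is locally normal.

By (3.1), the same argument applies to the vectors $B\Omega$, where $B$ is a Weyl operator. These form a total set. Strong convergence and continuity follow for local $A$, and then for all $A\in\mathcal A$.

*Second step.* Suppose that $B_R$ is supported in $\Lambda_R$, with $\|B_R\|\le1$ and $\|B_R\|_1\le e^{o(R)}$. The first estimate of Proposition 3.2, summed over dyadic scales, gives
$$\omega_t(B_R)=\omega(\alpha^{(t)}_{\Lambda_{2R}}(B_R))+O(R^{-\eta/2}).\tag{4.2}$$
Take first $B_R=H_{\Lambda_R}(H_{\Lambda_R}+E_R)^{-1}$. The resolvent identity and $|\nabla V|\le CV$ give $\|B_R\|_1\le CR^d$. By monotonicity and conservation of $H_{\Lambda_{2R}}$,
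$$N_{\omega_t}(\Lambda_R,E_R)\le N_\omega(\Lambda_{2R},E_R)+O(R^{-\eta/2})=O(R^{-\eta/2}).$$
So $\omega_t\in\mathcal S$. We decrease $\eta$ so that (1.1) holds for both $\omega$ and $\omega_t$.

Take next $B_R=\alpha^{(t')}_{\Lambda_R,E_R}(A)$, with $A$ a Weyl operator. This choice is allowed by (2.2). By Proposition 3.1, the left side of (4.2) tends to $(\omega_t)_{t'}(A)$. By (2.3), and by Proposition 3.1 applied to $e^{-itH_{\Lambda_{2R}}}\Omega$, the right side is $\omega(\alpha^{(t+t')}_{\Lambda_{2R}}(A))+o(1)$. Weyl operators determine a locally normal state, so the group law follows. $\square$

*Proof of Theorem 1.2.* We may assume that the support of $A$ contains $0$ and that $R$ is large. Let $R_0$ be an integer comparable to $R$ such that $\Lambda_{R_0}$ does not meet the support of $B$. For $R'=2^jR_0$, apply Proposition 3.2 to $\Lambda_{R'}\subset\Lambda_{2R'}$, with
$$E^\theta=R'/(2v(1+|t|)).$$
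We may assume $E\ge R'^d$, since otherwise the theorem is trivial. Then
$$\Delta^2\le CKR'^d/E\le CK(1+|t|)^{1/\theta}R'^{\,d-1/\theta}.$$
Summation over $j$ bounds $\pi_t(A)-\alpha^{(t)}_{\Lambda_{R_0}}(A)$ on $\Omega$, and also on $B\Omega$ by (3.1). Finally, $\alpha^{(t)}_{\Lambda_{R_0}}(A)$ commutes with $B$. $\square$

*Proof of Theorem 1.3.* The cutoff will now grow with time. Fix $t>0$, the case $t<0$ being identical. Set $K'=3^dK$ and write $t=k\tau$ with $4vK'^\theta\tau\le1$. For a large integer $r$ put
$$E_j=K'(2^jr)^d,\qquad1\le j\le k.$$
Let $U_\Lambda(t')$ be the propagator generated by $H_{\Lambda,E_j}$ on $[(j-1)\tau,j\tau]$. Since $d\theta=1$,
$$v\tau\sum_{i\le j}E_i^\theta\le2^jr/2.\tag{4.3}$$
We prove by induction on $j$ that, uniformly for $t'\le j\tau$ and for cubes $\Lambda$ of side at most $r^3$,
$$\|(e^{-it'H_\Lambda}-U_\Lambda(t'))\Omega\|=O(r^{-\infty}).\tag{4.4}$$

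Let $t'\in[(j-1)\tau,j\tau]$ and $\chi_x=\chi(V_x/E_j)$, so that $\|\chi_x\|_1\le C$. Choose a cube $Q\subset\Lambda$, of side at most $2^{j+1}r+1$, containing $\Lambda\cap(x+\Lambda_{2^jr})$. By (2.3) and (4.3),
$$\|\chi_xU_\Lambda(t')\Omega\|\le\|\chi_xU_Q(t')\Omega\|+O(r^{-\infty}).$$
By (1.2), $\|\mathbf 1(H_Q>E_j)\Omega\|=O(r^{-\infty})$. We use the induction hypothesis for $Q$ up to time $(j-1)\tau$, and Proposition 3.1 on the last step. This replaces $U_Q(t')\Omega$ by $e^{-it'H_Q}\Omega$. Lemma 2.1 then gives
$$\|\chi_xU_\Lambda(t')\Omega\|=O(r^{-\infty}).\tag{4.5}$$

Set $E_*=Kr^{3d}$. By (1.2) and Proposition 3.1 we may replace $H_\Lambda$ by $H_{\Lambda,E_*}$ in (4.4). Since $|V_x^{E_*}-V_x^{E_j}|\le CE_*\chi_x$, Duhamel's formula and (4.5), on this step and the earlier ones, prove (4.4).

Now take $r=\lceil\sqrt R\rceil$ and $R\le R'\le2R$. For a Weyl operator, (4.4), (2.3) and (4.3) give
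$$\omega\big(\alpha^{(t)}_{\Lambda_{R'}}(A)-\alpha^{(t)}_{\Lambda_R}(A)\big)=O(R^{-\infty}),$$
locally uniformly in the parameters of $A$. We sum over dyadic scales and use the quantum Lévy theorem. $\square$

*Proof of Theorem 1.4.* Set $M(t)=\sup_xe_x(t)$ and $r(t)=C_2\int_0^tM^\theta$. For fixed weights $f_x$,
$$\frac d{dt}\sum_xf_xe_x=\sum_{x,y}(f_x-f_y)\,p_y\cdot\partial_{q_y}V_x,\qquad|p_y\cdot\partial_{q_y}V_x|\le CM^\theta(e_x+e_y).$$
Let $\varphi(a)=(1+e^a)^{-1}$, which satisfies $|\varphi'(a+b)|\le e^{|b|}|\varphi'(a)|$. Take the moving weights $f_x(t')=\varphi(|x-x_0|-r(t)+r(t'))$. For $C_2$ large, $\sum_x f_xe_x$ decreases on $[0,t]$. Therefore $M(t)\le CM(0)(1+r(t))^d$, and $\dot r\le C(1+r)^{d\theta}$. The theorem follows by integration. $\square$

## 5. Transfer of energy along a chain.

The building block is the system
$$\ddot X=-X(X^2-\mu Y^2),\qquad\ddot Y=-Y(Y^2-\mu X^2),\tag{5.1}$$
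at energy $\frac12(\dot X^2+\dot Y^2)+\frac14(X^4-2\mu X^2Y^2+Y^4)=\frac14$. The next result is proved in Appendix A. It says that the energy can be passed from $X$ to $Y$ with control of the sign of what remains.

**Proposition 5.1.** *There is $\mu\in\,]0,1[$ with the following property. For all $H,\delta>0$ there are continuous functions $a$ and $\tau$ on $[-1,1]\times[0,H]$, with $0<a<\delta$ and $\tau>0$, such that the solution with*
$$X(0)=0,\quad\dot X(0)>0,\quad Y(0)=a(\sigma,h),\quad\dot Y(0)=h\,a(\sigma,h)$$
*satisfies, at time $\tau(\sigma,h)$,*
$$Y=0,\quad\dot Y>0,\quad|X|+|\dot X|<\delta,$$
*and also $\sigma X>0$ and $\sigma\dot X>0$ if $\sigma=\pm1$.*

We fix this $\mu$. Let $\gamma$ be a solution of $\ddot\gamma=-\gamma^3$ with energy $1/4$, and $P$ its period. We say that a function is $\eta$-close to a periodic function $c_0$ if, on each interval of length at most $1/\eta$, it differs by at most $\eta$ from a translate of $c_0$. The following lemma is proved in Appendix B.

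**Lemma 5.2.** *There are $\lambda,\eta>0$ and $C_0\ge1$ such that the following holds for the equation $\ddot\xi=c\,\xi$ on $[0,D]$, with $D\ge1$.*

*(i) If $c$ is $\eta$-close to $\mu\gamma^2$, there is a unique solution with $\xi(0)=0$ and $\xi(D)=1$. It satisfies $\dot\xi(D)>0$ and $|\xi(t)|+|\dot\xi(t)|\le C_0e^{-\lambda(D-t)}$. The same holds with time reversed.*

*(ii) If $c$ is $\eta$-close to $-\gamma^2$ or to $0$, all transfer matrices have norm at most $C_0e^{\lambda D/10}$.*

Set $g_0=g_{\pm2}=1$, $g_{\pm1}=-\mu$, and $g_j=0$ otherwise. We consider the chain
$$\ddot y_n=-y_n\sum_mb_{nm}y_m^2,\qquad n\ge0,\tag{5.2}$$
where $b$ is symmetric, $b_{nm}=0$ for $|n-m|>2$, and
$$|b_{nm}/b_{nn}-g_{n-m}|\le\varepsilon,\qquad b_{nn}=\kappa_n^4\ge1,\qquad\kappa_n\asymp(n+1)^\beta,\quad\beta>0.\tag{5.3}$$

**Proposition 5.3.** *There is $\varepsilon>0$, depending only on $\mu$, with the following property. Assume (5.3) and let $N$ be large. Then there are times $0=t_0<\dots<t_N$ and a solution of (5.2) such that*
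$$t_{n+1}-t_n\le C\kappa_n^{-1}\log(n+N),\qquad\dot y_n(t_n)\ge1/2 .$$
*On $[t_n,t_{n+1}]$ one has $\kappa_m|y_m|+|\dot y_m|\le C$ for all $m$, and*
$$|y_m|+|\dot y_m|\le\kappa_m^{-2}\qquad\text{if }m\notin\{n,n+1,n+2\}.$$
*The constant $C$ does not depend on $N$. If $\beta>1$, the same holds with an infinite sequence $(t_n)$.*

*Proof.* We treat the infinite sequence. For the finite one, we set $y_m=0$ for $m>N$, stop at $t_N$, and drop the conditions on the missing modes.

*First step: the parameters.* Take $H=2C_0$. We choose successively $\delta$ small, the functions $a$ and $\tau$, then $\varepsilon$ small, and finally $N$ large. Set
$$k_n=\lambda^{-1}(30+10\beta)\log(n+N),\qquad\zeta_n=e^{-\lambda k_n/2}.$$
Then $0\le k_{n+1}-k_n\le1$ and
$$\kappa_n^4\zeta_n^2\le C(n+N)^{-30}.\tag{5.4}$$

On $[t_n,t_{n+1}]$ we use the scaled variables $Y_m=\kappa_ny_m$ and the scaled time $\kappa_nt$. Velocities are unchanged, and the coefficients become $b_{ml}/b_{nn}$. This interval consists of a *transfer phase*, of scaled length $\tau(\sigma_n,h_n)$, followed by a *waiting phase*, of scaled length $D_n$. The *leading* modes are $n$ and $n+1$ during the transfer, and $n+1$ during the waiting.

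The unknowns are the numbers
$$\sigma_n\in[-1,1],\quad h_n\in[0,H],\quad D_n\in[k_n,2k_n],\quad E_n\in[\tfrac14-\varepsilon,\tfrac14+\varepsilon],$$
together with a guess $z_m$ for $y_m^2$, for each phase and each mode which is not leading. We regard $z_m$ as an element of $L^\infty(0,1)$, by an affine parameter $r\in[0,1]$ on the phase. We require $0\le z_m\le\zeta_m^2$, except that in the waiting phase $n$ we require
$$0\le\kappa_n^2z_n\le(2C_0\delta)^2e^{-2\lambda k_nr},\qquad0\le\kappa_n^2z_{n+2}\le(2C_0\delta)^2e^{-2\lambda k_n(1-r)}.\tag{5.5}$$
With the product of the usual and weak-star topologies, the unknowns form a compact convex metrizable set $\mathcal K$. For every point of $\mathcal K$, the total duration is at most $N^2$.

*Second step: a trial solution.* Given a point of $\mathcal K$, we solve (5.2) with $y_m^2$ replaced by $z_m$ whenever $m$ is not leading.

(a) In the transfer phase $n$, we start from
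$$Y_n=0,\qquad Y_{n+1}=a(\sigma_n,h_n),\qquad\dot Y_{n+1}=h_n\,a(\sigma_n,h_n).$$
We choose $\dot Y_n>0$ so that the energy of this pair is $E_n$. By (5.3) and (5.4), this is an arbitrarily small perturbation of (5.1) over a bounded time. The strict inequalities of Proposition 5.1 therefore hold at the end of the phase, where $(Y_{n+1},\dot Y_{n+1})$ is within $O(\delta^2)$ of $(0,1/\sqrt2)$.

(b) In the waiting phase $n$, we continue $Y=Y_{n+1}$. It solves $\ddot Y=-(1+O(\varepsilon))Y^3+fY$, with a constant cubic coefficient. By (5.4) and (5.5), $\|f\|_{L^1}+\|f\|_{L^\infty}=O(\delta^2)$. Its energy thus remains $\frac14+O(\delta^2)$.

For $\delta$ small, $(Y,\dot Y)$ is therefore as close as we wish to a translate of $(\gamma,\dot\gamma)$ on each interval of length $1/\eta$. Let $\Theta_n$ be the final value of the continuous argument of $\dot Y+iY$, which starts near $0$. Let $j_n$ be an integer nearest to $3k_n/(2P)$. Then
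$$\Theta_n<2\pi j_n\ \text{ if }D_n=k_n,\qquad\Theta_n>2\pi j_n\ \text{ if }D_n=2k_n.\tag{5.6}$$

(c) In the same phase, the linear equations for $Y_n$ and $Y_{n+2}$ fall under Lemma 5.2(i). We solve them with boundary conditions. The function $Y_n$ starts from the position reached in (a) and ends at $0$. The function $y_{n+2}$ starts from $0$ and ends at $a(\sigma_{n+1},h_{n+1})/\kappa_{n+1}$. The squares $y_n^2$ and $y_{n+2}^2$ then satisfy (5.5), and
$$h'_{n+1}:=\frac{\dot y_{n+2}(t_{n+1}-)}{a(\sigma_{n+1},h_{n+1})}\in[0,H].$$
Let $F_n$ be the velocity of $Y_n$ at the end of the transfer, minus its velocity at the start of the waiting. The latter velocity has the sign opposite to $Y_n$. Hence, by (a),
$$\sigma_nF_n>0\qquad\text{if }\sigma_n=\pm1.\tag{5.7}$$

(d) The mode $m$ is now defined from the start of the waiting phase $m-2$ to the end of the waiting phase $m$ (from time $0$ if $m\le1$). At the ends given by (c), its scaled position and velocity are $O(e^{-\lambda k_m})$. We continue it backward and forward from these ends by its linear equation.

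In the waiting phases $m-3$ and $m+1$, its coefficient is $\eta$-close to $-\gamma^2$. In the waiting phases $m-4$ and $m+2$, it is $\eta$-close to $0$. The transfer phases in between have bounded length and bounded coefficients. By Lemma 5.2(ii), the growth in each direction is at most $Ce^{2\lambda k_m/5}$.

In all the remaining phases the unscaled coefficient is $O(N^{-30})$, by (5.4). The further growth is thus at most $CN^2$. Throughout the continuation,
$$|y_m|+|\dot y_m|\le CN^2e^{-3\lambda k_m/5}\le\zeta_m.\tag{5.8}$$

*Third step: the fixed point.* The total energy $\frac12\sum\dot y_m^2+\frac14\sum b_{ml}y_m^2y_l^2$, just after $t_n$, has the form $E_n+R_n$. By (5.4) and (5.8), $R_n$ is a uniformly convergent series and $|R_n|\le\varepsilon$. We define a map of $\mathcal K$ into itself by
$$z_m\mapsto y_m^2,\quad h_n\mapsto h'_n,\quad E_n\mapsto\tfrac14-R_n,\quad\sigma_n\mapsto[\sigma_n-F_n],\quad D_n\mapsto[D_n-\Theta_n+2\pi j_n].$$
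The brackets denote the nearest point of the allowed interval, and $h_0$ is left unchanged.

The $z_m$ enter the equations linearly. Their weak-star convergence therefore implies uniform convergence of positions and velocities on each phase. So the map is continuous, and it has a fixed point by the Schauder-Tychonoff theorem.

At the fixed point, (5.2) holds in every phase. By (5.6) and (5.7), $D_n$ and $\sigma_n$ are not endpoints of their intervals. Hence $F_n=0$ and $\Theta_n=2\pi j_n$. All positions and velocities are then continuous, except possibly $\dot y_n$ at $t_n$. This velocity is positive on both sides of $t_n$, and the total energy equals $\frac14$ on both sides. It is therefore continuous as well, and it is close to $1/\sqrt2$. The stated bounds follow from the construction, (5.4) and (5.8). $\square$

## 6. Blow-up in a quartic crystal.

*The potential.* Let $L$ be large and $\nu=4L+3$. We index the components of $q_x$ by $i\in\mathbb Z/\nu\mathbb Z$, read the index of $g$ modulo $\nu$, and set
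$$V=1+\frac14\sum_{i,j}g_{i-j}\,\rho_i\rho_j,\qquad\rho_i=\sum_{y\in\Lambda_L}q_{y,i}^2.\tag{6.1}$$

**Lemma 6.1.** *The potential (6.1) satisfies (H) with $s=4$.*

*Proof.* Write $Q_\mu(\rho)=\sum g_{i-j}\rho_i\rho_j$. The form $Q_1$ is nonnegative on nonnegative vectors (a special case of [H-P]). Indeed, take a minimizer on the simplex with minimal support. The form $Q_1$ is affine along the direction which moves mass from $i$ to $i+2$, so this support does not contain both $i$ and $i+2$. On such a support, $Q_1$ is a sum of terms $\rho_i^2$ and $(\rho_i-\rho_{i+1})^2$.

It follows that $Q_\mu=\mu Q_1+(1-\mu)Q_0\ge(1-\mu)\sum\rho_i^2$. $\square$

With $k(z)=(2L+1-|z|)_+$ and $\mathbf k(x)=\prod_{a=1}^dk(x_a)$, the equations of motion are
$$\ddot q_{x,i}=-q_{x,i}\sum_{x',j}g_{i-j}\,\mathbf k(x-x')\,q_{x',j}^2.\tag{6.2}$$

*The generations.* Fix a power of two $\ell_0>2L$. If $\ell$ is a power of two and $u$ is an integer with $\ell/2\le u\le\ell$, set
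$$S_u=\{u,-u\}+2\ell\mathbb Z .$$
When $u$ is itself a power of two, both possible choices of $\ell$ give the same set.

We define a path $u(n)\in\mathbb N^d$, starting from $u(0)=(\ell_0,\dots,\ell_0)$. For $\ell=2\ell_0,4\ell_0,\dots$ in turn, we raise $u_1$ from $\ell/2$ to $\ell$ by unit steps, then $u_2$, and so on up to $u_d$. The $n$-th generation is
$$G_n=S_{u_1(n)}\times\dots\times S_{u_d(n)}.$$
Its points approach each other in pairs and merge. Its density $w_n$ satisfies $w_n\asymp(n+1)^{-d}$.

**Lemma 6.2.** *If $d\ge2$ and $G_n$, $G_m$ are at distance at most $2L$ in the supremum norm, then $|n-m|\le4L$.*

*Proof.* If $u$ and $u'$ lie in the same interval $[\ell/2,\ell]$, then $\operatorname{dist}(S_u,S_{u'})=|u-u'|$. If $\ell_0\le u\le\ell/2$, then $\operatorname{dist}(S_u,S_\ell)\ge\ell_0$, because $S_u$ is $\ell$-periodic and $S_\ell\subset\ell\mathbb Z$.

Let $n<m$. Let $a$ be the coordinate which is moving at step $m$, and $a'\ne a$ the one which moved just before it, if there is one. The two facts, applied to $a'$, show that $n$ precedes the end of the run of $a'$ by at most $2L$ steps. The first fact, applied to $a$, shows that $u_a$ makes at most $2L$ steps between $n$ and $m$. $\square$

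*Proof of Theorem 1.5.* We look for a solution of the form
$$q_{x,i}=y_n/\sqrt{w_n}\quad\text{if }x\in G_n\text{ and }i\equiv n\ (\mathrm{mod}\ \nu),\tag{6.3}$$
all the other coordinates being zero. By Lemma 6.2 and the choice of $\nu$, this definition is consistent, and generations $n$ and $m$ interact in (6.2) only if $|n-m|\le2$. The zero coordinates satisfy (6.2) trivially.

Let $|n-m|\le2$. For each $a$, the integers $u_a(n)$ and $u_a(m)$ lie in a common interval $[\ell_a/2,\ell_a]$, with $\ell_a\ge2\ell_0$ a power of two. The two corresponding sets are orbits of the group of maps $z\mapsto\pm z+2\ell_aj$. Hence, for every $x\in G_n$,
$$\frac1{w_m}\sum_{x'\in G_m}\mathbf k(x-x')=\prod_{a=1}^d\ell_a\Big(k\big(u_a(n)-u_a(m)\big)+k\big(2\ell_a-u_a(n)-u_a(m)\big)\Big)=:B_{nm}.$$
So (6.2) reduces exactly to (5.2), with the symmetric coefficients $b_{nm}=g_{n-m}B_{nm}$.

Each factor of $B_{nm}$ is at least $\ell_a(2L-1)$, and changes by at most $2\ell_a$ when $u_a(m)$ changes by one. Therefore $B_{nm}/B_{nn}=1+O(1/L)$. Moreover $B_{nn}\ge1$ and $B_{nn}\asymp(n+1)^d$. For $L$ large, (5.3) holds with $\beta=d/4$.

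Take the solution of Proposition 5.3. Since $w_m^{-1/2}\asymp\kappa_m^2$, all generations other than $n,n+1,n+2$ have uniformly bounded positions and momenta on $[t_n,t_{n+1}]$. In particular, the data are bounded uniformly in $N$, and the solution is bounded up to each $t_n$. For $x\in G_n$,
$$e_x(t_n)\ge\frac1{8w_n}\ge c\,n^d .$$

If $d=2$ or $3$, then $t_N\le CN^{1-d/4}\log N$, and (ii) follows.

If $d\ge5$, then $\beta>1$ and $T=\lim t_n$ is finite, which gives the blow-up. Each mode has bounded acceleration, so its position and velocity have limits at $T$. These limits are at most $\kappa_m^{-2}$, so the configuration at time $T$ is bounded.

Finally, $G_m$ is at distance at least $c(m+1)$ from the origin, and so it has at most $CR^d(m+1)^{-d}$ points in $\Lambda_{R+L}$. Each of them contributes an energy $O((m+1)^d)$. At any time only three generations are not uniformly bounded. This gives the bound $CR^d$ and completes the proof of (i). $\square$

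## Appendix A. Two coupled oscillators. Proof of Proposition 5.1.

Let $0<\mu\le1$. On the energy level $\frac14$, system (5.1) has the periodic orbits $\Gamma_1=\{Y=\dot Y=0\}$ and $\Gamma_2=\{X=\dot X=0\}$. Their transverse equation is $\ddot\xi=\mu\gamma^2\xi$, whose monodromy matrix has positive entries and determinant one. So both orbits are hyperbolic, with multiplier $\varrho>1$, and the unstable Floquet solution satisfies $\xi_+>0$ and $\dot\xi_+>0$.

One branch of the unstable manifold of $\Gamma_1$ consists of solutions $Z_c$, $c>0$, which behave like $(\gamma,c\,\xi_+)$ as $t\to-\infty$. They depend analytically on $c\ge0$ and continuously on $\mu$, and
$$Z_{\varrho c}(t)=Z_c(t+P).\tag{A.1}$$
On $Z_c$, the number $\dot X+iX$ never vanishes. We let $\Theta(c,t)$ be its continuous argument, normalized to agree with that of $Z_0$ at $-\infty$. Then
$$\Theta(\varrho c,t)=\Theta(c,t+P)-2\pi.\tag{A.2}$$
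We shall also use the variables $v=(X+Y)/\sqrt2$ and $u=(X-Y)/\sqrt2$.

**Lemma A.1.** *If $\mu=1$, some $Z_c$ passes through a point where $u=0$, $v=\sqrt{2/5}$, $\dot v\ge\frac12$ and $0<\dot u\le\frac12$.*

*Proof.* Set $\phi=X^2-Y^2$, $m=Y^2$, $w=\dot Y/Y$ and $J=w+\frac23X\dot X$. We have $-m\le\phi\le1$ and
$$\dot w=\phi-w^2,\qquad\dot X^2=\tfrac12(1-\phi^2)-mw^2,$$
$$\dot J=\tfrac13+\phi-\phi^2-\tfrac23m\phi-(1+\tfrac23m)w^2 .$$
Suppose that $m\le\frac15$ and $J=J_0:=2/(3\sqrt{10})$. Then
$$w^2\le\tfrac4{45}+\tfrac89X^2\dot X^2\le\tfrac4{45}+\tfrac49(\phi+m)(1-\phi^2),$$
and therefore
$$\dot J\ge0.232+\phi-\phi^2-\tfrac23m\phi-0.504\,(\phi+m)(1-\phi^2).$$
The right side decreases with $m$. Taking $m=\frac15$ gives
$$\dot J\ge0.13+\phi\,(0.363-0.9\,\phi+0.504\,\phi^2)>0 .$$
Indeed, on $[-\frac15,0]$ this polynomial is increasing and exceeds $0.017$, while on $[0,1]$ the quadratic factor exceeds $-0.04$. So the inequality $J>J_0$ persists as long as $0<Y\le1/\sqrt5$.

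The same computation, with $m=0$, applies to the linearized equation along $\Gamma_1$. There, solutions with large initial $w$ converge to the periodic function $\dot\xi_+/\xi_+$. This function therefore satisfies $J\ge J_0$, and the inequality is strict because $\dot J>0$ at equality. Hence $J>J_0$ on $Z_c$ near $t=-\infty$.

Now $J$ is the derivative of $\log Y+X^2/3$, and $X^2\le1+Y^2$. So $Y$ stays positive and reaches $1/\sqrt5$ at a first time $t(c)$. Up to this time we have $0<w\le1$. For the lower bound, where $|X|\le Y$ one has $|X\dot X|\le1/\sqrt{10}$ and so $w>0$, while elsewhere $\ddot Y>0$. For the upper bound, $\dot w\le1-w^2$, so a value $w>1$ would lead to a blow-up in the past.

In particular $t(c)$ is continuous. By (A.1) and (A.2), $\Theta(c,t(c))$ takes all real values. When it equals $0$, we have $X=0$. When it equals $\pi/2$, we have $\dot X=0$ and $X>Y$, since otherwise the energy would give $\dot Y^2\ge0.48$, whereas $\dot Y^2\le\frac15$. At an intermediate value, $X=Y=1/\sqrt5$ and $\dot X\ge0$. There $\dot X^2+\dot Y^2=\frac12$ and $0<\dot Y<\dot X$, which gives the lemma. $\square$

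**Lemma A.2.** *If $\mu=1$, a solution issued from such a point has $\dot v>0$ at the next zero of $u$.*

*Proof.* The equations and the energy are
$$\ddot v=-2u^2v,\qquad\ddot u=-2v^2u,\qquad\tfrac12(\dot u^2+\dot v^2)+u^2v^2=\tfrac14 .$$
The data are parametrized by $b=\dot u(0)\in\,]0,\frac12]$. Consider the property that $u$ has a next zero $T$, with $\dot v>0$ on $[0,T]$. It holds for small $b$ and is open in $b$. By Sturm's theorem, it implies $T\le\pi/(\sqrt2\,v(0))$. If it failed for some $b$, there would thus be a solution with $u>0$ on $]0,T[$, $\dot v\ge0$, and $u(T)=\dot v(T)=0$.

For this solution, integration by parts on $[0,T]$ gives
$$\int\dot u^2=2\int u^2v^2=\int\dot v^2+v(0)\dot v(0).$$
Integrating the energy, we obtain
$$T=6\int_0^T\dot v^2+4v(0)\dot v(0).$$
By concavity $u\le t/2$, and the energy gives $uv\le\frac12$. So $\ddot v\ge-t/2$ and $\dot v\ge\frac12-t^2/4$. It follows that $T\ge\sqrt2$, and then
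$$T\ge\tfrac45\sqrt2+2\sqrt{2/5}>T':=2.39 .$$
It also follows that $v(t)\ge\sqrt{2/5}+0.38\min(t,T'/2)$ on $[0,T']$.

Let $\langle\cdot\rangle$ denote the average on $[0,T']$ with weight $\sin^2(\pi t/T')$. This weight is symmetric and increases on the first half, so $\langle\min(t,T'/2)\rangle\ge3T'/8$. Hence $\langle v\rangle\ge0.97$, and
$$2\langle v^2\rangle>1.88>\pi^2/T'^2 .$$
Thus $-d^2/dt^2-2v^2$ has a negative Dirichlet eigenvalue on $[0,T']$. This contradicts the existence of the positive solution $u$. $\square$

*End of the proof. First step: a symmetric connection.* By the two lemmas, for $\mu=1$ some $Z_c$ has a zero of $u$ at which $\dot u\dot v<0$. This remains true for $\mu<1$ close to $1$, and we fix such a $\mu$. The energy surface is now compact, and
$$\ddot u=-\tfrac12\big((1-\mu)u^2+(3+\mu)v^2\big)u .$$
The coefficient is nonnegative, and its integral over unit time intervals is bounded below. So the zeros of $u$, which are simple, have bounded gaps. Numbered from $t=-\infty$, they are analytic functions of $c\in[0,\infty[$.

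We follow the zero found above. This gives an injective analytic immersion $c\mapsto C(c)$, for $c>0$, into the section $\{u=0\}$, on which $(v,\dot v)$ are coordinates. At $c=0$ we have $\dot u\dot v>0$. So $\dot v$ changes sign at some $c^*>0$.

Exchanging $X$ with $Y$ and reversing time is a symmetry of (5.1). It acts on the section by $\mathcal R(v,\dot v)=(v,-\dot v)$. The curve $\mathcal RC$ therefore lies in the stable manifold of $\Gamma_2$, and it meets $C$ at $C(c^*)$.

*Second step: the two curves cross.* If $C$ is locally a graph $\dot v=f(v)$, then $f$ changes sign, and $C$ crosses $\mathcal RC$. Otherwise $C$ is a graph $v=f(\dot v)$. The odd analytic function $f(\dot v)-f(-\dot v)$ then either changes sign or vanishes identically. It remains to exclude the case where the two curves share an arc.

Suppose that $C(c)=\mathcal RC(c'(c))$ on a maximal interval, with $c'$ continuous and monotone. Assume that this interval has an endpoint in $]0,\infty[$. If $c'$ has a finite positive limit there, the identity extends by analyticity. If $c'$ tends to $0$ or $\infty$, it passes through infinitely many points of a set $\varrho^{\mathbb Z}c'_0$. These correspond to a single orbit, so $c$ passes through infinitely many points of a set $\varrho^{\mathbb Z}c_0$, which is impossible.

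The interval is therefore $]0,\infty[$. Then $X>0$ for large $t$ on every $Z_c$, locally uniformly in $c$. So $\Theta(c,t)$ ultimately lies in $]2\pi n,2\pi n+\pi[$, with an integer $n$ independent of $c$. This contradicts (A.2).

*Third step: the functions $a$ and $\tau$.* Consider the return maps to $\{X=0,\dot X>0\}$ near $\Gamma_1$ and to $\{Y=0,\dot Y>0\}$ near $\Gamma_2$. By Hartman's theorem [HA], a smooth planar diffeomorphism is $C^1$ conjugate to its linear part near a hyperbolic fixed point. We use such coordinates at both points.

By the second step, a small arc of the local unstable curve of $\Gamma_1$ is carried by the flow across the local stable curve of $\Gamma_2$. For a small $\delta'$ and a large $j$, choose a subarc on which the unstable coordinate at $\Gamma_2$ goes from $-\delta'\varrho^{-j}$ to $\delta'\varrho^{-j}$ and stays between these values. We parametrize it by $\sigma\in[-1,1]$.

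After $j$ further returns, this subarc lies in $\{|X|+|\dot X|<\delta\}$. Its endpoints are close to the two unstable branches of $\Gamma_2$, and so they satisfy $\sigma X>0$ and $\sigma\dot X>0$.

Let $c(\sigma)>0$ be the unstable coordinate at $\Gamma_1$ of the point with parameter $\sigma$. The stable direction in the plane $(Y,\dot Y)$ has negative slope. Hence, for large $l$, there is a small continuous $a(\sigma,h)>0$ such that $(a,ha)$ has unstable coordinate $\varrho^{-l}c(\sigma)$, for all $h\in[0,H]$. After $l$ returns, this point tends to the point with parameter $\sigma$, uniformly as $l\to\infty$. The strict inequalities above therefore hold for large $l$. We take for $\tau(\sigma,h)$ the arrival time at the last section. $\square$

## Appendix B. Linear equations. Proof of Lemma 5.2.

(i) Suppose first that $c$ is a translate of $\mu\gamma^2$. Over an interval with length in $[1,2]$, the transfer matrix has positive entries and column sums greater than $1$. By compactness, these properties hold with uniform margins for all $c$ which are $\eta$-close to $\mu\gamma^2$, if $\eta$ is small.

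Divide $[0,D]$ into such intervals. At the division points, the solution with initial data $(0,1)$ lies in a fixed closed cone inside the open positive quadrant, and $\xi+\dot\xi$ grows geometrically. After normalization this gives (i), for some $\lambda>0$. The reversed statement follows because $\gamma^2(-t)$ is a translate of $\gamma^2$.

(ii) The equations $\ddot\xi=-\gamma^2\xi$ and $\ddot\xi=0$ have the periodic solutions $\gamma$ and $1$. Their transfer matrices therefore grow at most linearly. Choose a length $l$ over which their norms are less than $e^{\lambda l/20}$, for all translates. For $\eta$ small, the perturbed matrices over this length have norm at most $e^{\lambda l/10}$. Multiplying these bounds gives (ii). $\square$
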